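\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The generalized Erd\H{o}s--Moser conjecture holds for all large multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moree conjectured that $1^k+\cdots+(m-1)^k=am^k$ has no solution in integers with $k,m\ge 2$. We prove this for every $a$ beyond an absolute constant. More generally, the denominator of $(1^k+\cdots+(m-1)^k)/m^k$ exceeds any fixed power of $m/k$ once $k$ and $m/k$ are large.
\end{abstract}

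\maketitle

\section{Introduction}

\subsection{The generalized Erd\H{o}s--Moser equation}

Our main result concerns the power sum $S_k(m)=1^k+2^k+\cdots+(m-1)^k$.

\begin{theorem}
\label{T:main}
There is a constant $a_0$ such that for every integer $a\ge a_0$, the equation
\begin{equation}
\label{E:EM}
S_k(m)=am^k
\end{equation}
has no solution in integers $k,m\ge 2$.
\end{theorem}

Around 1950, Erd\H{o}s conjectured that there is no such solution for $a=1$. In that case Moser \cite{Mos53} showed that a solution must have $m>10^{10^6}$, and Gallot, Moree, and Zudilin \cite{GMZ11} raised the bound past $10^{10^9}$; see also \cite{MR26}. The \emph{generalized Erd\H{o}s--Moser conjecture}, due to Moree \cite{Mor96}, asserts that there is no solution for any $a\ge1$. Moree proved it for odd $k$, and also for $m<\max(10^{9\cdot10^6},\,10^{28}a)$; see \cite{Mor96} and \cite[Theorem~7]{Mor13}. For the different equation $aS_k(m)=m^k$, congruences exclude many values of $a$ \cite{BM16}. For \eqref{E:EM}, as far as we know, there was no $a\ge 1$ for which the set of solutions was even known to be finite.

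When $k$ is large compared with $a$, a solution of \eqref{E:EM} makes $k/m$ close to $\log(1+1/a)$, but not close enough to contradict an irrationality measure. We use instead that $(k,m)$ follows a transcendental curve to arbitrarily high order. Pad\'e approximation then bounds $k$ by a power of $a$. In the remaining range, Runge's method puts the solutions on algebraic curves, and the denominators of the Bernoulli numbers rule these curves out.

\begin{remark}
The exponent $k=1$ must be excluded, since $S_1(2a+1)=a(2a+1)$. Comparison with an integral shows that \eqref{E:EM} implies
\begin{equation}
\label{E:integral}
a<\frac{m}{k+1}<a+1.
\end{equation}
So Theorem~\ref{T:main} says that $m/k$ is bounded on the set of pairs $k,m\ge2$ with $m^k\mid S_k(m)$.
\end{remark}

\begin{remark}
We do not prove the whole conjecture. Finitely many values of $a$ remain, including $a=1$, and we have not computed $a_0$. It is now known that $\log 2$ has irrationality exponent $2$ \cite{LJZ26}. This does not dispose of $a=1$, because a solution gives an approximation $2k/(2m-3)$ to $\log 2$ with error of order exactly $m^{-2}$ \cite{GMZ11}.
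\end{remark}

\subsection{Denominators of normalized power sums}

We deduce Theorem~\ref{T:main} from a statement in which the multiplier may be rational. Denominators are always taken in lowest terms.

\begin{theorem}
\label{T:denominator}
For every integer $A\ge1$, there is a constant $C$ such that if $k\ge C$ and $m\ge Ck$, then the denominator of $S_k(m)/m^k$ is greater than $(m/k)^A$.
\end{theorem}

A lower bound on $k$ is needed, since for fixed $k$ the denominator is at most $m^k$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $C$ from Theorem~\ref{T:denominator} with $A=1$. By \eqref{E:integral}, a solution with $a\ge C$ has $m\ge Ck$, and hence $k<C$. For each fixed $k\ge2$,
\[
2(k+1)\frac{S_k(m)}{m^k}=2m-(k+1)+\frac{k(k+1)}{6m}+O_k(m^{-2}),
\]
which is not an integer when $m$ is large. Thus only finitely many solutions $(a,k,m)$ have $a\ge C$.
\end{proof}

\subsection{Structure of the paper}

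It remains to prove Theorem~\ref{T:denominator}. Suppose that it fails for some $A$. Then there is a sequence of pairs $(k,m)$ with $k\to\infty$ and $m/k\to\infty$ for which $r=S_k(m)/m^k$ has denominator at most $(m/k)^A$. Put
\[
n=k+1,\qquad \lambda=\frac nm,\qquad s=\frac1n,\qquad g=\lambda r,\qquad y=\frac1r.
\]
Then $\lambda\to0$ and $s\to0$. In Sections \ref{S:expansions}--\ref{S:large}, limits and estimates are taken along this sequence, and we discard finitely many terms whenever convenient. Implied constants may depend on any fixed auxiliary data, but not on the term of the sequence.

Section~\ref{S:expansions} gives two expansions of $g$. After passing to a subsequence, the ratio $\log n/\log(1/\lambda)$ either is bounded or tends to infinity. Sections \ref{S:small} and~\ref{S:large} obtain a contradiction in these two cases. Section~\ref{S:Pade} proves an approximation lemma used in Section~\ref{S:large}.

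\section{Two expansions}
\label{S:expansions}

Define the Bernoulli numbers by $X/(e^X-1)=\sum_{i\ge0}B_iX^i/i!$. They satisfy $|B_i|\le i!$ and
\begin{equation}
\label{E:Bernoulli}
nS_k(m)=\sum_{i=0}^{n-1}\binom ni B_i m^{n-i};
\end{equation}
see \cite[Chapter~15]{IR90}. Let $\calO=\Q[T][[X]]$, and define
\[
\pi_i(T)=\prod_{j=0}^{i-1}(1-jT),\qquad G=\sum_{i\ge0}\frac{B_i}{i!}\,\pi_i(T)X^i\in\calO.
\]
For $F\in\calO$, let $F_{<N}\in\Q[X,T]$ be the sum of the terms of degree less than $N$ in $X$. Dividing \eqref{E:Bernoulli} by $m^n$ gives $g=G_{<n}(\lambda,s)$. Since $0\le\pi_i(s)\le1$ for $i<n$, we have
\begin{equation}
\label{E:lambda expansion}
g=G_{<N}(\lambda,s)+O(\lambda^N)\qquad\text{for each fixed $N$.}
\end{equation}
In particular, $g\to1$. Since $yg=\lambda$, it follows that $y/\lambda\to1$.

The second expansion is in powers of $s$; compare \cite[Theorem~1]{GMZ11}.

\begin{lemma}
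\label{L:s expansion}
There are functions $g_0,g_1,\ldots\in\Q(X,e^X)$, holomorphic for $|X|<1$, with $g_0=X/(e^X-1)$, such that for each fixed $M\ge1$,
\[
g=\sum_{l<M}g_l(\lambda)s^l+O(s^M).
\]
\end{lemma}

\begin{proof}
Write $\pi_i(T)=\sum_l c_l(i)T^l$. Then $c_0(i)=1$, and $c_l(i)=-\sum_{j<i}j\,c_{l-1}(j)$ for $l\ge1$. By induction, $c_l$ is a polynomial with rational coefficients, and $|c_l(i)|\le i^{2l}$ for $l\ge 1$ and all integers $i\ge0$. Define
\[
g_l(X)=\sum_{i\ge0}\frac{B_i}{i!}\,c_l(i)X^i=c_l\Bigl(X\frac{d}{dX}\Bigr)\frac{X}{e^X-1}.
\]
Let $\pi_i'=\pi_i(s)$ for $i<n$, and $\pi_i'=0$ for $i\ge n$. We claim that, uniformly in $i$,
\[
\pi_i'-\sum_{l<M}c_l(i)s^l=O\bigl((i^2s)^M\bigr).
\]
If $i^2s\le1/2$, then $i<n$, and the left side is at most $\sum_{l\ge M}(i^2s)^l$ in absolute value. If $i^2s>1/2$, then each term on the left is $O((i^2s)^M)$. This proves the claim. Multiply it by $B_i\lambda^i/i!$ and sum over $i$, using $\lambda\le1/2$.
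\end{proof}

\section{Exponents of polynomial size}
\label{S:small}

Suppose that $\log n/\log(1/\lambda)$ is bounded. Then $n$, $m$, and the denominator of $r$ are at most fixed powers of $1/\lambda$. So there is a fixed integer $b\ge1$ such that $\lambda$, $s$, $g$ have a common denominator at most $\lambda^{-b}$.

We may assume that the values of $\lambda$ are distinct. Each infinite subsequence of the points $(\lambda,s,g)$ has a Zariski closure in affine $3$-space over $\Q$, whose coordinates we call $X,T,U$. Pass to a subsequence whose closure $V$ is minimal. Then $V$ is irreducible over $\Q$, and $\dim V\ge1$. Moreover, a polynomial in $\Q[X,T,U]$ that vanishes at infinitely many of the points vanishes on $V$.

For $P\in\Q[X,T,U]$, let $P^*=P(X,T,G)\in\calO$. By \eqref{E:lambda expansion}, for fixed $P$ and $N$,
\begin{equation}
\label{E:substitution}
P(\lambda,s,g)=(P^*)_{<N}(\lambda,s)+O(\lambda^N).
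\end{equation}
The next lemma is the principle behind Runge's method \cite{Run87}.

\begin{lemma}
\label{L:Runge}
Let $P\in\Q[X,T,U]$ have total degree at most $D$, and let $N=bD+1$. If $(P^*)_{<N}(\lambda,s)=O(\lambda^N)$, then $P$ vanishes on $V$.
\end{lemma}

\begin{proof}
By \eqref{E:substitution}, the rational number $P(\lambda,s,g)$ is $O(\lambda^{bD+1})$. Its denominator is $O(\lambda^{-bD})$, so it is eventually $0$.
\end{proof}

We now exclude each possible dimension of $V$. In the first two cases, $D$ is a large fixed integer and $N=bD+1$.

\medskip

{\bfseries Case 1. $\dim V=3$.}

If $\deg P\le D$, then the coefficient of $X^i$ in $P^*$ has degree at most $D+i$ in $T$. Thus the condition $(P^*)_{<N}=0$ consists of at most $N(D+N)=O(D^2)$ linear equations in the $\binom{D+3}{3}$ coefficients of $P$. For large $D$, there is a nonzero solution. By Lemma~\ref{L:Runge} it vanishes on $V$, which is impossible.

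\medskip

{\bfseries Case 2. $\dim V=2$.}

Let $Q$ be an irreducible polynomial defining $V$. Since $s\ne0$, it is not divisible by $T$. Setting $T=0$ in $Q^*$ gives $Q(X,0,X/(e^X-1))$, which is nonzero because $e^X$ is transcendental over $\Q(X)$. Hence $Q^*=X^hF$ for some $h\ge0$ and some $F\in\calO$ whose constant term $F_0\in\Q[T]$ is nonzero. Apply \eqref{E:substitution} to $Q$, with $N+h$ in place of $N$, and divide by $\lambda^h$. This gives
\begin{equation}
\label{E:F small}
F_{<N}(\lambda,s)=O(\lambda^N).
\end{equation}

Filter $\calO/(F,X^N)$ by powers of $X$. Each of the $N$ graded pieces is a quotient of $\Q[T]/(F_0)$, so $\dim_\Q\calO/(F,X^N)\le N\deg F_0=O(D)$. Choose two of the coordinates $X,T,U$ that are algebraically independent on $V$. The polynomials of degree at most $D$ in these two form a space of dimension $\binom{D+2}{2}$. So for large $D$, one of them, say $P\ne0$, satisfies $P^*\equiv FF'\pmod{X^N}$ for some $F'\in\calO$. Then $(P^*)_{<N}\equiv F_{<N}F'_{<N}\pmod{X^N}$ in $\Q[X,T]$, and \eqref{E:F small} gives $(P^*)_{<N}(\lambda,s)=O(\lambda^N)$. By Lemma~\ref{L:Runge}, $P$ vanishes on $V$, contrary to the choice of the two coordinates.

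\medskip

{\bfseries Case 3. $\dim V=1$.}

The points $(\lambda,s,g)$ converge to $(0,0,1)$, so infinitely many of them lie on one complex branch of $V$ at that point. The geometric components of $V$ are Galois conjugate, and $X$ takes infinitely many values on $V$, so $X$ is nonconstant on each component. By Puiseux's theorem, the branch has a parametrization
\[
(X,T,U)=(t^h,\sigma(t),\gamma(t)).
\]
Here $h\ge1$, and $\sigma$ and $\gamma$ are convergent power series with algebraic coefficients, algebraic over $\Q(t)$, with $\sigma(0)=0$. By \eqref{E:lambda expansion}, for each $N$ the function $\gamma(t)-G_{<N}(t^h,\sigma(t))$ is $O(|t|^{hN})$ along a sequence of nonzero values of $t$ tending to $0$. Therefore
\begin{equation}
\label{E:branch}
\gamma(t)\equiv\sum_{i<N}\frac{B_i}{i!}\,\pi_i(\sigma(t))\,t^{hi}\pmod{t^{hN}}\qquad\text{for every $N$.}
\end{equation}

Eisenstein's theorem says that if $\sum\alpha_jt^j\in\overline{\Q}[[t]]$ is algebraic over $\Q(t)$, then there is an integer $c\ge1$ such that every $c^{j+1}\alpha_j$ is an algebraic integer; see \cite{DvdP92}. So we can choose an odd prime $p$, and an extension $\nu$ of the $p$-adic valuation to $\overline{\Q}$, such that all coefficients of $\sigma$ and $\gamma$ have $\nu\ge0$.

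Take $N=p$ in \eqref{E:branch}, and compare coefficients of $t^{h(p-1)}$. By the von Staudt--Clausen theorem \cite[Chapter~15]{IR90}, $\nu(B_i)\ge0$ for $i<p-1$, while $\nu(B_{p-1})=-1$. Thus the left side and the terms with $i<p-1$ contribute numbers with $\nu\ge0$. Since $\sigma(0)=0$, the term with $i=p-1$ contributes $B_{p-1}/(p-1)!$, which has valuation $-1$. This is a contradiction.

\section{Exponents of superpolynomial size}
\label{S:large}

Suppose that $\log n/\log(1/\lambda)\to\infty$. Since $y/\lambda\to1$,
\begin{equation}
\label{E:n large}
ny^h\to\infty\qquad\text{for every fixed $h$.}
\end{equation}
The denominator of $y$ is the numerator of $r$, which is at most $r(m/k)^A$. Since $m/k\le y^{-2}$, it is at most $y^{-\kappa}$, where $\kappa=2A+1$.

We will construct an integer polynomial whose value at $(\lambda,s)$ is nonzero but too small for its denominator. The first of the two lemmas below supplies the polynomial. It does not involve our sequence, and its proof is in Section~\ref{S:Pade}. For a vector $u$, let $|u|$ be the largest absolute value of a coordinate.

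\begin{lemma}
\label{L:approximation}
Let $\kappa,M,R$ be positive integers with $R\ge72\kappa M$, and let $\Theta$ be an $M\times R$ matrix over $\Q[Y,Z]$. Then there are positive constants $y_0$ and $L_0$ and a finite set $\calF$ of nonzero vectors in $\Q[Y]^R$ with the following property. Let $y\in(0,y_0)$ be rational with denominator at most $y^{-\kappa}$, let $L\ge L_0$ be an integer, and let $v\in\Q^R$ satisfy $v\cdot f(y)\ne0$ for all $f\in\calF$. Then there exists $u\in\Z^R$ such that
\[
v\cdot u\ne0,\qquad |u|\le y^{-4\kappa L},\qquad |\Theta(y,\log(1+y))\,u|\le y^{4\kappa L}.
\]
\end{lemma}

\begin{lemma}
\label{L:curve}
Fix $M\ge1$. There is a function $\Lambda(T,Y)=\sum_l\Lambda_l(Y)T^l$, holomorphic near $(0,0)$, such that $\Lambda_0=\log(1+Y)$, every $\Lambda_l$ lies in the field $\Q(Y,\log(1+Y))$, and
\[
\lambda=\Lambda(s,y)+O(s^M).
\]
\end{lemma}

\begin{proof}
Let $\Phi(X,T,Y)=X-Y\sum_{l<M}g_l(X)T^l$. At the origin, $\Phi=0$ and $\partial\Phi/\partial X=1$. So near the origin, $\Phi$ is the product of $X-\Lambda(T,Y)$ and a nowhere vanishing holomorphic function, for some holomorphic $\Lambda$. Since $yg=\lambda$, Lemma~\ref{L:s expansion} gives $\Phi(\lambda,s,y)=O(s^M)$, and the estimate follows.

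The formula for $g_0$ gives $\Phi(\log(1+Y),0,Y)=0$, so $\Lambda_0=\log(1+Y)$. By implicit differentiation, each $\Lambda_l$ with $l\ge1$ is a rational function over $\Q$ in the partial derivatives of $\Phi$ at $(\log(1+Y),0,Y)$. These lie in $\Q(Y,\log(1+Y))$, because all derivatives of the $g_l$ lie in $\Q(X,e^X)$.
\end{proof}

Since $\log(1+Y)$ is transcendental over $\Q(Y)$, a nonzero $\Delta\in\Q[Y,Z]$ gives a function $\Delta(Y,\log(1+Y))$ with some finite order of vanishing $h$ at $0$. Hence
\begin{equation}
\label{E:lower}
|\Delta(y,\log(1+y))|\gg y^h.
\end{equation}

Take $D=576\kappa$, $M=8D$, and $R=(D+1)^2$, so that $R\ge72\kappa M$. Identify a vector $u$ with $R$ coordinates with the polynomial $u(X,T)=\sum_{0\le i,j\le D}u_{ij}X^iT^j$. Consider the linear map sending $u$ to the coefficients of $1,T,\ldots,T^{M-1}$ in $u(\Lambda(T,Y),T)$. Its matrix has entries in $\Q(Y,\log(1+Y))$. So it is the value at $Z=\log(1+Y)$ of $\Theta/\Delta$, for some matrix $\Theta$ over $\Q[Y,Z]$ and some nonzero $\Delta\in\Q[Y,Z]$. By Lemma~\ref{L:curve}, Taylor's theorem, and \eqref{E:lower}, there is a fixed $h$ such that, uniformly in $u$,
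\begin{equation}
\label{E:value}
|u(\lambda,s)|\ll y^{-h}\,|\Theta(y,\log(1+y))\,u|+|u|\,s^M.
\end{equation}

We apply Lemma~\ref{L:approximation} to this $\Theta$ and to the integer vector $v$ with coordinates $(mn)^D\lambda^is^j$, for which $v\cdot u=(mn)^Du(\lambda,s)$. To check the hypothesis on $v$, regard $f\in\calF$ as a nonzero polynomial in $X,T,Y$, and write $f=T^jf_1$ with $T\nmid f_1$. Since $\lambda=\log(1+y)+O(s)$,
\[
f_1(\lambda,s,y)=f_1(\log(1+y),0,y)+O(1/n).
\]
This is eventually nonzero, by \eqref{E:lower} and \eqref{E:n large}. Hence so is $v\cdot f(y)$.

Let $L$ be the least integer with $y^{-4\kappa L}\ge n^{4D}$. By \eqref{E:n large}, $L\to\infty$. Lemma~\ref{L:approximation} gives $u\in\Z^R$ with $v\cdot u\ne0$ and
\[
|u|\le n^{4D}y^{-4\kappa},\qquad |\Theta(y,\log(1+y))\,u|\le n^{-4D}.
\]
Also $m=n/\lambda\le n^2$. Now \eqref{E:value} yields
\[
1\le|v\cdot u|\ll n^{3D}\bigl(y^{-h}n^{-4D}+n^{4D}y^{-4\kappa}n^{-8D}\bigr)=n^{-D}\bigl(y^{-h}+y^{-4\kappa}\bigr).
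\]
The right side tends to $0$ by \eqref{E:n large}, a contradiction. So Theorem~\ref{T:denominator} follows from Lemma~\ref{L:approximation}.

\section{Graded Pad\'e approximants}
\label{S:Pade}

We now prove Lemma~\ref{L:approximation}. The approximants will depend on formal parameters $Y$ and $Z$, so that they can be differentiated without enlarging $R$. This is the idea of the graded Pad\'e approximants of G.~V.~Chudnovsky \cite{Chu84}; see also \cite{CC85,Zud95,FR23,Chu26}. The nonvanishing argument is a form of Shidlovskii's lemma \cite[Chapter~3]{Shi89}. The subspaces that it singles out play the role of the Harder--Narasimhan filtration in the work of Faltings and W\"ustholz \cite{FW94}.

\subsection{The module of approximants}

Choose $d\ge1$ such that the entries of $\Theta$ have degree at most $d$ in each variable. Let $E$ be the space of vectors in $\Q[Y,Z]^R$ of degree less than $d$ in each variable, and let $\omega=\dim E=Rd^2$. The operator $\partial=\partial/\partial Z$ is nilpotent on $E$. Call a $\Q$-subspace $W\subset E$ \emph{stable} if $\partial W\subset W$, and put $\rho(W)=\dim_\Q\Theta W$. The vectors in $\Theta E$ have degree less than $2d$ in each variable, so $\rho(E)\le4Md^2$.

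Call a nonzero stable subspace $W$ \emph{extremal} if $\rho(W')>\rho(W)$ for every other stable subspace $W'$ of the same dimension. There is at most one in each dimension. In each extremal $W$, choose $f_W\ne0$ with $\partial f_W=0$, so that $f_W\in\Q[Y]^R$. Let $\calF$ be the set of these vectors.

Let $x$ be a new variable. From now on, $\deg$ means degree in $x$. For $P=P(x;Y,Z)\in E[x]$, put
\[
P^\natural=P(x;Y,Z-\log(1+x))=\exp(-\log(1+x)\,\partial)P\in E[[x]].
\]
For $N\ge1$, define
\[
\calM_N=\{P\in E[x]:\Theta P^\natural\equiv0\pmod{x^N}\}.
\]
This is a $\Q[x]$-module containing $x^NE[x]$. If $W$ is stable, then $P\mapsto P^\natural$ induces an automorphism of $W[x]/x^NW[x]$, so
\begin{equation}
\label{E:codimension}
\dim_\Q W[x]/(\calM_N\cap W[x])=N\rho(W).
\end{equation}

A submodule of finite codimension in $W[x]$ has a \emph{reduced basis}, meaning a basis $(P_i)$ whose leading coefficients are linearly independent: take a basis with the least sum of degrees. For such a basis,
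\begin{equation}
\label{E:reduced}
\deg\sum_ih_iP_i=\max_i(\deg h_i+\deg P_i)\qquad\text{for all $h_i\in\Q[x]$.}
\end{equation}
Also, $\sum_i\deg P_i$ is the degree of the determinant of the basis, which is the codimension of the submodule.

\begin{lemma}
\label{L:span}
For each $N\ge1$, there exist an extremal subspace $W$ and elements $P_1,\ldots,P_w\in\calM_N$ of degree at most $4MN/R+\omega$ whose values at any nonzero rational $x$ span $W$.
\end{lemma}

\begin{proof}
Let $P_1,\ldots,P_\omega$ be a reduced basis of $\calM_N$, with degrees $\delta_1\le\cdots\le\delta_\omega$. By \eqref{E:codimension}, $\delta_1\le N\rho(E)/\omega\le4MN/R$. Let $w$ be the least index such that $w=\omega$ or $\delta_{w+1}\ge\delta_w+2$. Then $\delta_w\le\delta_1+\omega$, which gives the degree bound. Let $\calW$ be the $\Q(x)$-span of $P_1,\ldots,P_w$. By \eqref{E:reduced},
\begin{equation}
\label{E:gap}
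\text{every element of $\calM_N$ of degree at most $\delta_w+1$ lies in $\calW$.}
\end{equation}

Let $\nabla=(1+x)\frac{d}{dx}-\partial$. Then $(\nabla P)^\natural=(1+x)\frac{d}{dx}P^\natural$, so $x\nabla$ preserves $\calM_N$. It raises degrees by at most $1$. By \eqref{E:gap} and the Leibniz rule, $\nabla\calW\subset\calW$.

We show next that $\calW$ is defined over $\Q$. Let $\Omega\in(\bigwedge^wE)[x]$ be a generator of the line $\bigwedge^w\calW$ whose coordinates have no common factor. On the exterior power, $\nabla$ acts as $(1+x)\frac{d}{dx}-\partial$, where $\partial$ acts by the Leibniz rule and is still nilpotent. We have $\nabla\Omega=c\,\Omega$ for some $c\in\Q(x)$. Since the coordinates of $\Omega$ are coprime, $c$ is a polynomial. Since $\nabla$ does not raise degrees, $c$ is constant. Write $\Omega=\sum_i\Omega_i(1+x)^i$ with $\Omega_i\in\bigwedge^wE$. Then $\partial\Omega_i=(i-c)\Omega_i$, so $\Omega_i=0$ unless $i=c$. Thus the line $\bigwedge^w\calW$ has a constant generator, and $\calW=W\otimes\Q(x)$ for some subspace $W\subset E$. This $W$ is stable, because $\nabla=-\partial$ on $E$.

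The module $\calM_N\cap W[x]=\calM_N\cap\calW$ has reduced basis $P_1,\ldots,P_w$. It contains $x^NW$, so the values of this basis at any nonzero rational $x$ span $W$. By \eqref{E:codimension}, $N\rho(W)=\delta_1+\cdots+\delta_w$.

Finally, let $W'$ be stable of dimension $w$, with $\rho(W')\le\rho(W)$. Choose a reduced basis of $\calM_N\cap W'[x]$, with degrees $\delta_1'\le\cdots\le\delta_w'$. By \eqref{E:reduced}, the elements of $\calM_N$ of degree less than $\delta_i$ lie in the span of $P_1,\ldots,P_{i-1}$, so $\delta_i'\ge\delta_i$ for each $i$. But $\sum\delta_i'=N\rho(W')\le N\rho(W)$, so $\delta_i'=\delta_i$ for each $i$. By \eqref{E:gap}, this basis lies in $\calW$, so $W'=W$. Hence $W$ is extremal.
\end{proof}

\subsection{Small approximants}

We use the following form of Siegel's lemma, due to Bombieri and Vaaler \cite[Theorem~2]{BV83}. If $J$ is an integer matrix with linearly independent rows and nonzero kernel, then its kernel has a $\Q$-basis of integer vectors $Q_i$ with $\prod_i|Q_i|\le\sqrt{\det(JJ^{\mathsf T})}$.

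\begin{proof}[Proof of Lemma~\ref{L:approximation}]
Take $L_0=2\omega$ and $N=9\kappa L$, and assume that $y<1/6$. Then $d\le L$ and $4MN/R+\omega\le L$. In this proof, implied constants depend only on $\Theta$ and $\kappa$; in particular, they do not depend on $y$, $L$, or $v$. Let
\[
K=\{Q\in\calM_N:\deg Q<2L\}.
\]
For $Q\in K$, define $Q^{[j]}\in\Q^R$ by
\begin{equation}
\label{E:jets}
Q\bigl(y+(1+y)t;\,y,\,-\log(1+t)\bigr)=\sum_{j\ge0}Q^{[j]}t^j.
\end{equation}

\medskip

{\bfseries Step 1. The functionals $Q\mapsto v\cdot Q^{[j]}$, for $0\le j<L$, are independent on $K$.}

By Lemma~\ref{L:span}, there are an extremal $W$ and a $P\in\calM_N$ of degree at most $L$ whose value at $x=y$ is $f_W$. Then $v\cdot P^{[0]}=v\cdot f_W(y)\ne0$. The elements $(x-y)^iP$ with $0\le i<L$ lie in $K$. The substitution in \eqref{E:jets} turns $x-y$ into $(1+y)t$. So the values of the $L$ functionals on these $L$ elements form a triangular matrix with nonzero diagonal entries.

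\medskip

{\bfseries Step 2. One of the functionals is nonzero on a small integer vector.}

Use the monomials in $x,Y,Z$ to view $K$ as a subspace of $\Q^{2\omega L}$. It is defined by at most $4Md^2N=O(L)$ linear equations. For $h<d$ and $i<N$, the coefficient of $x^i$ in $\log(1+x)^h$ has denominator dividing $\operatorname{lcm}(1,\ldots,N)^d$, which is $e^{O(L)}$ by Chebyshev's estimate. Its absolute value is at most $2^N$, by Cauchy's estimate on $|x|=1/2$. So the equations can be taken to have integer coefficients of absolute value at most $e^{O(L)}$.

Apply Siegel's lemma to a maximal independent set of these equations, and bound the determinant by Hadamard's inequality. We obtain a basis of $K$ consisting of integer vectors $Q_i$ with $\prod_i|Q_i|\le e^{O(L^2)}$. By Step~1, the common kernel of the $L$ functionals has codimension $L$ in $K$, so at least $L$ of the $Q_i$ lie outside it. Every $|Q_i|$ is at least $1$. Hence there are an integer vector $Q\in K$ and an index $j<L$ with
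\[
v\cdot Q^{[j]}\ne0\qquad\text{and}\qquad|Q|\le e^{O(L)}.
\]

\medskip

{\bfseries Step 3. A multiple of $Q^{[j]}$ satisfies the required bounds.}

Let $q\le y^{-\kappa}$ be the denominator of $y$. Put
\[
\mu=q^{2L+d}\operatorname{lcm}(1,\ldots,L)^d,\qquad u=\mu\,Q^{[j]}.
\]
By \eqref{E:jets}, $u\in\Z^R$. Also $v\cdot u\ne0$ and $\mu\le e^{O(L)}y^{-3\kappa L}$. Cauchy's estimate for \eqref{E:jets} on $|t|=1/2$ gives $|Q^{[j]}|\le e^{O(L)}$, so
\begin{equation}
\label{E:u}
|u|\le e^{O(L)}y^{-3\kappa L}.
\end{equation}

Let $z=\log(1+y)$, and let
\[
H(x)=\Theta(y,z)\,Q(x;y,z-\log(1+x))
\]
be the value of $\Theta Q^\natural$ at $(Y,Z)=(y,z)$. This function is holomorphic for $|x|<1$ and is bounded by $e^{O(L)}$ for $|x|\le1/2$. Since $Q\in\calM_N$, it vanishes to order at least $N$ at $0$. By the Schwarz lemma, $|H(x)|\le e^{O(L)}(2|x|)^N$ for $|x|\le1/2$.

Substitute $x=y+(1+y)t$. Then $1+x=(1+y)(1+t)$, so $z-\log(1+x)=-\log(1+t)$, and the coefficient of $t^j$ in $H$ is $\Theta(y,z)Q^{[j]}$. For $|t|\le y$, we have $|x|\le3y<1/2$. Cauchy's estimate on $|t|=y$ gives
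\[
|\Theta(y,z)Q^{[j]}|\le e^{O(L)}(6y)^Ny^{-L}\le e^{O(L)}y^{8\kappa L}.
\]
Multiplying by $\mu$, we obtain
\begin{equation}
\label{E:Theta u}
|\Theta(y,z)u|\le e^{O(L)}y^{5\kappa L}.
\end{equation}
If $y_0$ is small enough in terms of $\Theta$ and $\kappa$, then the factors $e^{O(L)}$ in \eqref{E:u} and \eqref{E:Theta u} are at most $y^{-\kappa L}$. This proves Lemma~\ref{L:approximation}, and with it Theorems \ref{T:denominator} and~\ref{T:main}.
\end{proof}

\begin{thebibliography}{GMZ11}

\bibitem[BM16]{BM16}
I.~N.~Baoulina and P.~Moree, \emph{Forbidden integer ratios of consecutive power sums}, From Arithmetic to Zeta-Functions, Springer, 2016; arXiv:1510.06064.

\bibitem[BV83]{BV83}
E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem[CC85]{CC85}
D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Number Theory (New York, 1983--84), Lecture Notes in Math., vol.~1135, Springer, 1985, 9--51.

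\bibitem[Chu84]{Chu84}
G.~V.~Chudnovsky, \emph{On some applications of Diophantine approximations}, Proc. Nat. Acad. Sci. U.S.A. \textbf{81} (1984), 1926--1930.

\bibitem[Chu26]{Chu26}
G.~V.~Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation}, preprint, 2026, arXiv:2610.28079.

\bibitem[DvdP92]{DvdP92}
B.~M.~Dwork and A.~J.~van der Poorten, \emph{The Eisenstein constant}, Duke Math. J. \textbf{65} (1992), 23--43.

\bibitem[FW94]{FW94}
G.~Faltings and G.~W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem[FR23]{FR23}
S.~Fischler and T.~Rivoal, \emph{Rational approximations to values of $E$-functions}, preprint, 2023, arXiv:2312.12043.

\bibitem[GMZ11]{GMZ11}
Y.~Gallot, P.~Moree, and W.~Zudilin, \emph{The Erd\H{o}s--Moser equation $1^k+2^k+\cdots+(m-1)^k=m^k$ revisited using continued fractions}, Math. Comp. \textbf{80} (2011), 1221--1237.

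\bibitem[IR90]{IR90}
K.~Ireland and M.~Rosen, \emph{A classical introduction to modern number theory}, 2nd ed., Grad. Texts in Math., vol.~84, Springer, 1990.

\bibitem[LJZ26]{LJZ26}
J.~Liu, K.~Jiang, and P.~Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, preprint, 2026, arXiv:2610.10192.

\bibitem[MR26]{MR26}
E.~Mehdi-Nezhad and A.~M.~Rahimi, \emph{A two-sided continued-fraction criterion for the Erd\H{o}s--Moser equation and Erd\H{o}s's 1949 problem}, preprint, 2026, arXiv:2611.28637.

\bibitem[Mor96]{Mor96}
P.~Moree, \emph{Diophantine equations of Erd\H{o}s--Moser type}, Bull. Austral. Math. Soc. \textbf{53} (1996), 281--292.

\bibitem[Mor13]{Mor13}
P.~Moree, \emph{Moser's mathemagical work on the equation $1^k+2^k+\cdots+(m-1)^k=m^k$}, Rocky Mountain J. Math. \textbf{43} (2013), 1707--1737; arXiv:1011.2940.

\bibitem[Mos53]{Mos53}
L.~Moser, \emph{On the diophantine equation $1^n+2^n+3^n+\cdots+(m-1)^n=m^n$}, Scripta Math. \textbf{19} (1953), 84--88.

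\bibitem[Run87]{Run87}
C.~Runge, \emph{Ueber ganzzahlige L\"osungen von Gleichungen zwischen zwei Ver\"anderlichen}, J. Reine Angew. Math. \textbf{100} (1887), 425--435.

\bibitem[Shi89]{Shi89}
A.~B.~Shidlovskii, \emph{Transcendental numbers}, De Gruyter Stud. Math., vol.~12, Walter de Gruyter, 1989.

\bibitem[Zud95]{Zud95}
W.~Zudilin, \emph{On rational approximations of values of a certain class of entire functions}, Sb. Math. \textbf{186} (1995), 555--590.

\end{thebibliography}

\end{document}
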